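# The exact power limit of model-X variable selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the largest power that any procedure can achieve at a given false discovery rate in linear and logistic regression, when the sample size is proportional to the dimension. The covariates may be correlated and non-Gaussian. The limit is the Bayes tradeoff curve of a Gaussian sequence model whose noise level solves a one-dimensional variational problem. It is attained by a procedure that does not know the prior and that controls the false discovery rate in finite samples under every law of the response given the covariates. No model-X knockoff filter attains it, whatever the construction and statistic. We also find the exact power of the best conditional randomization test in the linear model.

## 1. Introduction

The conditional randomization test (CRT) and model-X knockoffs [7] are valid with any statistic. Wang and Janson [25] computed their power for three statistics in the linear model. They closed by asking about correlated covariates, binary responses, and bounds that hold for every statistic. Behind these lies a more basic question: how much power is possible at all, and how much of it does model-X validity cost?

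The best previous results known to us are the following.

- **Particular statistics.** Exact power is known for marginal, least-squares and lasso-based statistics with i.i.d. Gaussian covariates [11, 25, 26].
- **Optimal power.** Ahn, Lin and Mei [1] conjectured the optimal tradeoff for the linear model with isotropic Gaussian covariates, using the replica method. They proposed valid procedures and conjectured that these are near-optimal when the prior is known.
- **Knockoffs.** Spector and Fithian [23] identified the best statistic for a fixed knockoff construction, under a local dependence condition. Li and Fithian [13] proved universal power bounds for fixed-X knockoffs.
- **Posteriors.** The limiting mutual information is known for i.i.d. designs [3, 21] and certain structured designs [5, 14, 24]. Sáenz and Sur [22] characterized posterior marginals for isotropic Gaussian designs and strongly log-concave priors. Such priors cannot have the atom at zero that testing requires.

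We answer the basic question and address all three questions of [25]. Theorem 1 gives the limiting law of the local false discovery rates. Theorem 2 gives the optimal power and shows that neither validity nor ignorance of the prior reduces it. Theorems 3 and 4 treat knockoffs and the CRT over all statistics.

These are information-theoretic results. Our optimal procedure is not computationally efficient, and we claim no useful convergence rate.

## 2. Setting and results

### Covariates and validity

The data $(X,Y)$ consist of $n$ i.i.d. copies of $(x,y)$. The vector $x\in\mathbb R^p$ is centered, with known law and covariance $\Sigma$. Put $\zeta_j=x_j-E[x_j\mid x_{-j}]$. We assume:

**(X1)** For a constant $\kappa$ and all $v,j$: $\;Ee^{v\cdot x}\le e^{\kappa\|v\|^2}$, $\;Ee^{v\cdot\zeta}\le e^{\kappa\|v\|^2}$, and $E\zeta_j^2\ge1/\kappa$.

**(X2)** For every $t$, as $p\to\infty$,
$$\sup_{\|v\|_\infty\le t}\big|Ee^{iv\cdot x/\sqrt p}-e^{-v^\top\Sigma v/(2p)}\big|\to0 .$$

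Condition (X2) is a pointwise normality condition as in [18]. Both conditions hold for Gaussian covariates whose covariance has eigenvalues bounded away from $0$ and $\infty$. They also hold for independent sub-Gaussian blocks of bounded size with conditional variances bounded below.

Since $E[x\zeta^\top]=\operatorname{diag}(E\zeta_j^2)$, (X1) and Cauchy–Schwarz confine the eigenvalues of $\Sigma$ to a fixed compact subset of $(0,\infty)$.

Let $\mathcal H_0=\{j:y\perp x_j\mid x_{-j}\}$. A *selection rule* is a set $R\subseteq[p]$ computed from the data and independent randomness. Its false discovery proportion and true positive proportion are
$$\mathrm{FDP}=\frac{|R\cap\mathcal H_0|}{|R|\vee1},\qquad \mathrm{TPP}=\frac{|R\setminus\mathcal H_0|}{|\mathcal H_0^c|\vee1}.$$
A rule is *valid at level $q$* if $E\,\mathrm{FDP}\le q$ for **every** conditional law of $y$ given $x$.

### The model in which power is measured

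Let $n/p\to\alpha\in(0,\infty)$. The coefficients $\beta_j$ are i.i.d. from a law $\pi$ on $[-B,B]$, independent of $X$, with $\pi_0=\pi(\{0\})\in(0,1)$. Given $\beta$ and $x$,
$$y\sim P_{x\cdot\beta/\sqrt p},\qquad P_u(dy)=e^{uy-A(u)}P_0(dy),\qquad 0<A''\le K. \tag{1}$$
This includes logistic regression. After rescaling $y$, it includes the linear model $y=x\cdot\beta/\sqrt p+N(0,\sigma^2)$, with $K=\sigma^{-2}$.

Write $b_j=1\{\beta_j=0\}$. Lemma 3 shows that $\mathcal H_0=\{j:b_j=1\}$.

### The limit

Write $\mathsf I$ for mutual information and $G$ for a standard normal variable. Put $\theta=\Sigma^{1/2}\beta$. The *Gaussian sequence model* is
$$Z_s=\sqrt s\,\theta+g,\qquad g\sim N(0,I_p).$$
Assume that $\rho_p=E\|\theta\|^2/p\to\rho$ and that $\mathsf I(\beta;Z_s)/p\to I(s)$ for all $s\ge0$.

Let $\mathcal I(\mu)=\mathsf I(u;y)$ when $u\sim\mu$ and $y\sim P_u$. Define
$$H(M)=E\,\mathcal I\big(N(\sqrt{\rho-M}\,G,\,M)\big)\quad(0\le M\le\rho),$$
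and set $H(M)=H(\rho)$ for $M>\rho$. Put
$$H^*(r)=\max_{M\ge0}\{H(M)-rM/2\},\qquad \Psi(s)=I(s)+\alpha H^*(s/\alpha).$$

Call $\alpha$ *regular* if $\Psi$ has a unique minimizer $s_*$ and $I$ is differentiable at $s_*$. All but countably many $\alpha$ are regular (Lemma 1). **The asymptotic statements of Theorems 1–4 assume that $\alpha$ is regular.** In the linear model,
$$s_*=\arg\min_{s>0}\Big\{I(s)+\tfrac12(\sigma^2s-\alpha\log s)\Big\}. \tag{2}$$

Let $\nu$ be the limiting law of $P(\beta_j=0\mid Z_{s_*})$ for a uniformly random index $j$. The limits $\rho$, $I$ and $\nu$ always exist along subsequences, and we assume they exist. When $\Sigma=I_p$, they are computed from the scalar observation $\sqrt s\,\beta_1+G$.

With $\nu^{-1}$ the quantile function of $\nu$, define
$$V(z)=\int_0^z\nu^{-1}(w)\,dw,\qquad z_q=\max\{z\in[0,1]:V(z)\le qz\},$$
$$\boxed{\;\Pi(q)=\frac{z_q-V(z_q)}{1-\pi_0}\;}$$

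### Results

**Theorem 1 (local false discovery rates).** Let $\ell_j=P(\beta_j=0\mid X,Y)$.

(a) The empirical law of $\ell_1,\dots,\ell_p$ converges weakly to $\nu$, in probability.

(b) For every sequence of selection rules, $p^{-1}E\big|\sum_{j\in R}(b_j-\ell_j)\big|\to0$.

In the isotropic linear model, this proves the limiting FDP and TPP of the rule $\{j:\ell_j\le t\}$ stated in [1, Conjecture 1], for bounded priors and regular $\alpha$. It is a rigorous form of the decoupling predicted in [10], extended to correlated designs. The same type of sequence model describes the lasso [8].

**Theorem 2 (optimal power).** Fix $q\in(0,1)$.

(a) Every sequence of selection rules, even one that knows $\pi$, satisfies
$$\mathrm{TPP}\le\Pi(\mathrm{FDP})+o_P(1).$$

(b) There is an explicit rule $\widehat R_q$ that does not depend on $\pi$ or $B$, nor on $\sigma$ in the linear model. For all $n,p\ge2$ and every conditional law of $y$ given $x$, it satisfies
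$$E\,\mathrm{FDP}\le q,\qquad P(\mathrm{FDP}>q)\le q/p.$$
Under (1), its TPP converges in probability to $\Pi(q)$.

(c) The supremum of $E\,\mathrm{TPP}$ over rules valid at level $q$ converges to $\overline\Pi(q)$, where $\overline\Pi$ is the least concave majorant of $\Pi$ on $[0,1]$. The limit is the same if $E\,\mathrm{FDP}\le q$ is required only on average under the Bayesian model (1).

The majorant appears in (c) because a constraint on the mean FDP allows randomizing between two levels.

A *knockoff filter* has three ingredients [7].

- A matrix $\widetilde X$ is generated from $X$ and independent randomness. Swapping the columns $X_j$ and $\widetilde X_j$ preserves the law of $(X,\widetilde X)$, for each $j$.
- A statistic $W(X,\widetilde X,Y)\in\mathbb R^p$ is computed. The swap at $j$ negates $W_j$ and fixes the other entries.
- The filter selects $\{j:W_j\ge\tau\}$, where $\tau$ is the knockoff or knockoff+ threshold.

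We allow both $\widetilde X$ and $W$ to depend on $\pi$.

**Theorem 3 (knockoffs are never optimal).** Let $0<q<\pi_0$, and take any sequence of knockoff filters at level $q$.

(a) With $z'_q=\max\{z\in[0,1]:V(z)\le V(1)-V(1-qz)\}$,
$$\limsup E\,\mathrm{TPP}\le\frac{z'_q-V(z'_q)}{1-\pi_0}<\Pi(q).$$

(b) In the linear model with $x\sim N\big(0,\,I_p-(1-\lambda)\mathbf 1\mathbf 1^\top/p\big)$ and fixed $\lambda\in(0,1]$, the curve $\Pi$ does not depend on $\lambda$. Yet
$$\limsup E\,\mathrm{TPP}\le\frac{2KB^2\alpha\lambda}{(1-\sqrt q)^2(1-\pi_0)}.$$

Taking $\alpha$ large and then $\lambda$ small makes the optimal power arbitrarily close to $1$, and the power of every knockoff filter arbitrarily close to $0$. All pairwise correlations in this example are $O(1/p)$. It is a model-X counterpart of the phenomenon in [13].

**Theorem 4 (the best CRT).** In the linear model, add a covariate $x_0=\xi\cdot x+\zeta_0$, where $\xi$ is known and $\zeta_0\sim N(0,1)$ is independent of everything else. Give $x_0$ the coefficient $h/\sqrt n$ with $h>0$. The largest asymptotic power of a level-$a$ test of $y\perp x_0\mid x$ is
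$$\Phi\big(h/\tau_*-\Phi^{-1}(1-a)\big),\qquad \tau_*^2=\alpha/s_*=\sigma^2+2I'(s_*),$$
where $\Phi$ is the standard normal distribution function. It is attained by the distilled CRT [15] that uses the posterior mean to distill $Y-hX\xi/\sqrt n$.

## 3. The variational problem

Constants $c,C>0$ never depend on $p$. We use standard concentration inequalities [6], and the following identities for bounded $\theta$ [9, 20]:
$$\frac{d}{ds}\mathsf I(\theta;Z_s)=\tfrac12E\operatorname{tr}\operatorname{Cov}(\theta\mid Z_s),\qquad \frac{d^2}{ds^2}\mathsf I(\theta;Z_s)=-\tfrac12E\operatorname{tr}\big[\operatorname{Cov}(\theta\mid Z_s)^2\big]. \tag{3}$$
They also hold conditionally on other observations of $\beta$ that are independent of $g$.

Let $\phi(y)=1$ if $y>A'(0)$ and $\phi(y)=-1$ otherwise. Put $\bar\phi(u)=\int\phi\,dP_u$. Its derivative $\bar\phi'(u)=\operatorname{Cov}_{P_u}(\phi(y),y)$ is bounded, continuous and strictly positive.

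**Lemma 1.**

(a) $\mathcal I(\mu)\le K\operatorname{Var}(\mu)/2$, and $\mathcal I$ is continuous in the Wasserstein metric $W_2$.

(b) $H$ is nondecreasing, concave and $K/2$-Lipschitz.

(c) All minimizers of $\Psi$ lie in $(0,\alpha K]$, and all but countably many $\alpha$ are regular.

*Proof.* (a) We have $D(P_u\|P_v)\le K(u-v)^2/2$. The bound follows from $\mathcal I(\mu)\le\int D(P_u\|P_v)\,\mu(du)$, with $v$ the mean of $\mu$. Next,
$$\mathcal I(\mu)+D\Big(\int P_u\,\mu(du)\,\Big\|\,P_0\Big)=\int D(P_u\|P_0)\,\mu(du).$$
Both terms on the left are weakly lower semicontinuous, and the right side is $W_2$-continuous. Hence both terms are $W_2$-continuous.

(b) Let $\omega$ be a Brownian motion and $y\sim P_{\omega_\rho}$. Then $H(M)=\mathsf I(\omega_\rho;y)-\mathsf I(\omega_{\rho-M};y)$.

Split $\omega_\rho$ into increments $\Delta_l$ over intervals of equal length. By independence and exchangeability, $\mathsf I(\Delta_l;y\mid\Delta_{<l})=\mathsf I(\Delta_l;y,\Delta_{<l})$ is nondecreasing in $l$. So $v\mapsto\mathsf I(\omega_v;y)$ is nondecreasing and convex on every uniform grid. It is continuous by (a). Thus $H$ is nondecreasing and concave, and $0\le H(M)\le KM/2$ gives the Lipschitz bound.

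(c) The mean squared error of $\beta_j$ given $Z_s$ is bounded below, locally uniformly in $s$, even if $\beta_{-j}$ is revealed. By (3), $I$ is therefore strictly increasing and strictly concave. Since $H^*=0$ on $[K,\infty)$, the minimizers are at most $\alpha K$.

Gaussian integration by parts gives $\operatorname{Cov}(\omega_v,\phi(y))=vE\bar\phi'(\omega_\rho)$. Hence
$$H(\rho)-H(\rho-v)=\mathsf I(\omega_v;y)\ge\tfrac12\operatorname{Corr}(\omega_v,\phi(y))^2\ge cv.$$
So $H^*(r)=H(\rho)-r\rho/2$ for small $r$. Since $I(s)\le\frac12\log(1+s\rho)<s\rho/2$ for $s>0$, zero is not a minimizer.

The function $\mathcal F(\alpha)=\min_r\{I(\alpha r)+\alpha H^*(r)\}$ is concave, so it is differentiable off a countable set. Fix a point $\alpha$ of differentiability and a minimizer $s=\alpha r$. The concave function $\alpha'\mapsto I(\alpha'r)+\alpha'H^*(r)$ touches $\mathcal F$ from above at $\alpha$, so its only supergradient there is $\mathcal F'(\alpha)$. Thus $I$ is differentiable at $s$, and
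$$I(s)-sI'(s)=\mathcal F(\alpha)-\alpha\mathcal F'(\alpha).$$
The left side is strictly increasing in $s$, so $s$ is unique. ∎

In the linear model, $H(M)=\frac12\log(1+M/\sigma^2)$ on $[0,\rho]$. Consequently
$$\Psi(s)=I(s)+\tfrac12\big(\sigma^2s-\alpha-\alpha\log(\sigma^2s/\alpha)\big)\quad\text{for }\frac{\alpha}{\sigma^2+\rho}\le s\le\frac\alpha{\sigma^2}. \tag{4}$$
Because $0<2I'<\rho$, both sides decrease to the left of this interval and increase to its right. This proves (2).

## 4. Auditing selected sets with a small holdout

A vanishing fraction of the sample carries almost no information about any one variable. It nevertheless suffices to bound the FDP of very many large sets at once. We use a Fourier kernel of the kind introduced for estimating null proportions by Jin [12].

For $T\ge1$, let
$$h_T(z)=\frac2T\int_0^T\Big(1-\frac tT\Big)e^{t^2/2}\cos(tz)\,dt,\qquad F(v)=\frac{2(1-\cos v)}{v^2}.$$
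Then $Eh_T(\mu+G)=F(T\mu)$, $F(0)=1$ and $0\le F(v)\le\min(1,4/v^2)$. The function $h_T$ and its first three derivatives are bounded by $L_T=T^3e^{T^2/2}$.

Put $w_j=\zeta_j/(E\zeta_j^2)^{1/2}$. From $m$ i.i.d. rows, compute
$$S_j=m^{-1/2}\sum_{i=1}^m\phi(y_i)w_{ij},\qquad\text{and let }\mu_j=ES_j.$$
If $j\in\mathcal H_0$, then $\mu_j=0$.

**Lemma 2 (audit inequality).** There is $C_0=C_0(\kappa)$ with the following property. Take any conditional law of $y$ given $x$, any fixed $a\in[0,1]^p$ with at most $d\ge 1$ nonzero entries, and any $\lambda\ge1$. With probability at least $1-2e^{-\lambda}$,
$$\Big|\sum_ja_j\big[h_T(S_j)-F(T\mu_j)\big]\Big|\le C_0L_T\,d\,\sqrt{\frac{\lambda}{d\wedge m}}.$$

*Proof.* The left side is at most $2L_Td$, so we may assume $\lambda\le m$.

*Bias.* Since $\phi^2=1$, the variable $\phi(y)w_j$ has variance $1-\mu_j^2/m$. Its third absolute moment is bounded. Replacing the centered summands by standard normals one at a time gives
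$$|Eh_T(S_j)-F(T\mu_j)|\le CL_T\big(m^{-1/2}+\mu_j^2/m\big).$$
For unit vectors $v$ we have $|v\cdot\mu|/\sqrt m\le E|v\cdot w|\le C$. So $\|\mu\|^2/m\le C$, and the total bias is at most $CL_T(d/\sqrt m+1)$.

*Fluctuation.* Let $\Xi=\sum_ja_jh_T(S_j)$. A superscript $(i)$ means that the $i$th summand is deleted from every $S_j$. Taylor's formula gives
$$|\Xi-\Xi^{(i)}|\le\frac1{\sqrt m}\Big|\sum_ja_jh_T'(S_j^{(i)})w_{ij}\Big|+\frac{L_T}{2m}\sum_ja_jw_{ij}^2.$$
The right side does not involve $y_i$. By (X1), conditionally on the other rows, its sub-exponential norm is at most $\varsigma=CL_T(\sqrt{d/m}+d/m)$.

The $i$th Doob martingale increment of $\Xi$ equals that of $\Xi-\Xi^{(i)}$. By Jensen's inequality, its conditional sub-exponential norm is at most $2\varsigma$. The martingale Bernstein inequality then gives $|\Xi-E\Xi|\le C\varsigma\sqrt{m\lambda}$ with probability at least $1-2e^{-\lambda}$. ∎

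**Lemma 3.** In model (1), conditionally on $\beta$, we have $|\mu_j|\ge c\sqrt{m/p}\,|\beta_j|$. Consequently
$$\frac1pE\sum_j|F(T\mu_j)-b_j|\le\int_{\gamma\ne0}\min\Big(1,\frac{Cp}{mT^2\gamma^2}\Big)\pi(d\gamma), \tag{5}$$
which tends to zero as $mT^2/p\to\infty$.

*Proof.* Let $u=x\cdot\beta/\sqrt p$. The variable $u^0=u-\beta_j\zeta_j/\sqrt p$ is a function of $x_{-j}$. So for some $\tilde u$ between $u$ and $u^0$,
$$E[\phi(y)\zeta_j]=E\big[(\bar\phi(u)-\bar\phi(u^0))\zeta_j\big]=\frac{\beta_j}{\sqrt p}E\big[\bar\phi'(\tilde u)\zeta_j^2\big].$$
By (X1) and Cauchy–Schwarz, there is a constant $L$ with $E[\zeta_j^2;\,|u|,|u^0|\le L]\ge1/(2\kappa)$. On $[-L,L]$, $\bar\phi'$ is bounded below by a positive constant. ∎

### The rule $\widehat R_q$

Set $T=2+(\log p)^{1/3}$, $m=\lceil n/T\rceil$ and $D=\lceil p^{0.6}\rceil$.

1. Consider all priors on the grid $\{i/D:i\in\mathbb Z,\ |i|\le D\log p\}$ whose weights are multiples of $p^{-2}$. In the linear model, also let $\sigma$ range over $\{1/p,2/p,\dots,p\}$.
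2. For each choice, compute the posterior null probabilities from the first $n-m$ rows. For each $d\in[p]$, list the set of the $d$ variables with the smallest values. The number $\Lambda$ of entries in the list satisfies $\log\Lambda=O(p^{0.6}\log^2p)$.
3. From the last $m$ rows, compute for each listed set
$$\mathrm{cert}(R)=\frac1{|R|}\sum_{j\in R}h_T(S_j)+C_0L_T\sqrt{\frac{\log(2\Lambda p/q)}{|R|\wedge m}}.$$
4. Output a largest listed set with $\mathrm{cert}(R)\le q-q/p$. If there is none, output $\varnothing$.

**Proof of validity in Theorem 2(b).** Condition on the first $n-m$ rows. Since $F\ge0$ and $F(0)=1$,
$$|R\cap\mathcal H_0|\le\sum_{j\in R}F(T\mu_j).$$
By Lemma 2 and a union bound, with probability at least $1-q/p$ every listed set has $\mathrm{FDP}(R)\le\mathrm{cert}(R)$. On that event the output has $\mathrm{FDP}\le q-q/p$. Both guarantees follow. ∎

## 5. Mutual information with side information

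We will read off posterior null probabilities from the information carried by noisy queries. A *query of strength $t\in(0,\frac12]$* reveals a uniformly random index $j$ and a sign $U$ with $E[U\mid\beta,j]=tb_j$.

The experiment $\mathcal E(k,s,\mathbf t)$ consists of $k$ regression rows, the vector $Z_s$, and queries $(j_l,U_l)$ with strengths $\mathbf t=(t_1,\dots,t_N)$. These observations are independent given $\beta$. Write $\langle\cdot\rangle$ for the posterior average and primes for posterior draws. Put
$$J(k,s,\mathbf t)=\tfrac1p\,\mathsf I(\beta;\mathcal E),\qquad M(k,s,\mathbf t)=\tfrac1pE\|\theta-\langle\theta'\rangle\|^2=2\,\partial_sJ.$$
All estimates in this section are uniform over bounded $k/p$ and $s$, and over all $\mathbf t$ with $N\le p$. Regularity of $\alpha$ is not used.

With $u_i(\gamma)=x_i\cdot\gamma/\sqrt p$ and $Z=a'\theta+g$, define
$$\mathcal L(a,a')=\log\int\prod_{i\le k}e^{y_iu_i(\gamma)-A(u_i(\gamma))}\;e^{aZ\cdot\Sigma^{1/2}\gamma-a^2\gamma^\top\Sigma\gamma/2}\prod_{l\le N}\big(1+t_lU_l1\{\gamma_{j_l}=0\}\big)\,\pi^{\otimes p}(d\gamma).$$
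This is the log marginal density of the model with amplitude $a$, evaluated at data generated with amplitude $a'$.

**Lemma 4.** For bounded $a,a'$, we have $E|\mathcal L-E\mathcal L|\le Cp^{3/4}$. In the linear model, this remains true if the responses are generated with a different fixed positive noise variance.

*Proof.* Temporarily treat $\beta\in[-B,B]^p$ and $b\in\{0,1\}^p$ as unrelated fixed parameters, with $b$ generating the query answers. We first show that
$$\operatorname{Var}(\mathcal L\mid\beta,b)\le Cp. \tag{6}$$

Deleting a query changes $\mathcal L$ by at most $\log2$. As a function of $g$, $\mathcal L$ is $C\sqrt p$-Lipschitz.

Deleting row $i$ changes $\mathcal L$ by $\log\langle e^{\Upsilon}\rangle_{-i}$, where $\Upsilon(\gamma)=y_iu_i(\gamma)-A(u_i(\gamma))$ and the average $\langle\cdot\rangle_{-i}$ does not depend on that row. We have
$$\langle\Upsilon\rangle_{-i}\le\log\langle e^\Upsilon\rangle_{-i}\le\Upsilon(\beta)+\log_+\big\langle e^{\Upsilon-\Upsilon(\beta)}\big\rangle_{-i}.$$
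Here $E\Upsilon(\gamma)^2\le C$ uniformly in $\gamma$, and the last bracket has mean one. So the change has bounded second moment. For a mismatched noise variance, use $\Upsilon\le Cy_i^2$ for the upper bound. The Efron–Stein and Gaussian Poincaré inequalities now give (6).

Let $f(\beta,b)=E[\mathcal L\mid\beta,b]$. Its derivative in $\beta$ along a direction $v$ is the covariance of $\mathcal L$ with the score in that direction. The score has variance at most $C\|v\|^2$. By (6), $f$ is $C\sqrt p$-Lipschitz in $\beta$. Changing one $b_j$ affects on average at most $N/p\le1$ answers, so it changes $f$ by at most $C$.

Now restore $b=b(\beta)$. For vectors at Hamming distance $d$, we obtain $|f(\beta)-f(\tilde\beta)|\le C\sqrt{pd}$. The sets where $f$ is at most, and at least, its median each have probability at least $1/2$. By bounded differences, the mean Hamming distance to each is $O(\sqrt p)$. Hence $E|f-\operatorname{med}f|\le Cp^{3/4}$. Combine this with (6). ∎

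**Lemma 5.** Let $Q=\theta\cdot\theta'/p$ and $\bar Q=E\langle Q\rangle=\rho_p-M$. For fixed $s_1$,
$$\int_0^{s_1}E\langle|Q-\bar Q|\rangle\,ds\to0.$$

*Proof.* Let $s=a^2$ and $f(a)=E\mathcal L(a,a)/p$. Up to a constant, $f(a)=a^2\rho_p/2-J$. So $f'(a)=a\bar Q$, and $f$ is even, convex and locally Lipschitz. By definition,
$$\mathcal L(a,a\pm\epsilon)-\mathcal L(a,a)=\log\langle e^{\pm a\epsilon pQ}\rangle.$$
Nonnegativity of relative entropy gives $E\mathcal L(a,a\pm\epsilon)\le pf(a\pm\epsilon)$. Therefore
$$\tfrac1pE\log\big\langle e^{\pm a\epsilon p(Q-\bar Q)}\big\rangle\le f(a\pm\epsilon)-f(a)\mp\epsilon f'(a).$$
Both right sides are nonnegative. Use Jensen's inequality, the bound $e^{|v|}\le e^v+e^{-v}$, and Lemma 4 to obtain
$$a\epsilon\,E\langle|Q-\bar Q|\rangle\le f(a+\epsilon)+f(a-\epsilon)-2f(a)+Cp^{-1/4}.$$
The second difference of a Lipschitz function integrates to $O(\epsilon^2)$ over a bounded interval. Since $ds=2a\,da$, the integral in the lemma is at most $C\epsilon+Cp^{-1/4}/\epsilon$. Take $\epsilon=p^{-1/8}$. ∎

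**Lemma 6.** Let $\Delta(k,s)=p[J(k+1,s,\mathbf t)-J(k,s,\mathbf t)]$. For fixed $s_1$,
$$\int_0^{s_1}\big|\Delta(k,s)-H(M(k,s,\mathbf t))\big|\,ds\to0.$$

*Proof.* For a fresh row $x$, let $\mu_x$ be the posterior law of $x\cdot\beta'/\sqrt p$. Then $\Delta=E\,\mathcal I(\mu_x)$, which is bounded. By Lemma 5 and Markov's inequality, it suffices to show $\Delta\to H(M_\infty)$ along any sequence with $E\langle|Q-\bar Q|\rangle\to0$ and $M\to M_\infty$.

Two independent posterior draws $(\theta',\theta'')$ have the same joint law as $(\theta,\theta')$. Also $\|\theta\|^2/p\to\rho$ in probability. Hence, in probability,
$$\tfrac1p\|\theta'-\theta''\|^2\to2M_\infty,\qquad \tfrac1p\|\theta'-\langle\theta'\rangle\|^2\to M_\infty,\qquad \tfrac1p\|\langle\theta'\rangle\|^2\to\rho-M_\infty.$$

Let $\chi(t)=\langle\exp(it\,x\cdot(\beta'-\langle\beta'\rangle)/\sqrt p)\rangle$. By (X2),
$$E\chi(t)\to e^{-t^2M_\infty/2},\qquad E|\chi(t)|^2\to e^{-t^2M_\infty}.$$
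So the centered version of $\mu_x$ converges weakly in probability to $N(0,M_\infty)$. The convergence also holds in $W_2$, because the expected fourth moment is bounded.

By (X2) again, the mean of $\mu_x$ converges in law to $N(0,\rho-M_\infty)$. Lemma 1(a) and uniform integrability finish the proof. ∎

The next argument is a row-by-row version of adaptive interpolation [4]. It follows the characteristics of a Hamilton–Jacobi equation, in the spirit of [19].

**Proposition 7.** If $k/p\to\alpha'>0$, then uniformly in $\mathbf t$,
$$J(k,0,\mathbf t)=\min_{0\le s\le\alpha'K}\big\{J(0,s,\mathbf t)+\alpha'H^*(s/\alpha')\big\}+o(1).$$

*Proof.* Suppress $\mathbf t$. Draw $s_k$ uniformly from $[0,\epsilon]$. For $i=k-1,\dots,0$, set $s_i=s_{i+1}+r_i/p$, where $r_i\in[0,K]$ is a nondecreasing function of $s_{i+1}$, to be chosen. None of these maps shrinks distances. Hence every $s_i$ has density at most $1/\epsilon$.

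Write $M_i=M(i,s_{i+1})$. Since $M$ is nonincreasing in $s$,
$$p\big[J(i+1,s_{i+1})-J(i,s_i)\big]=H(M_i)-r_iM_i/2+\mathrm{err}_i,$$
where, at $s=s_{i+1}$,
$$|\mathrm{err}_i|\le|\Delta(i,s)-H(M(i,s))|+\tfrac K2\big[M(i,s)-M(i,s+K/p)\big].$$
The right side has integral $o(1)$ over any bounded range of $s$, uniformly in $i$. So $E|\mathrm{err}_i|\le o(1)/\epsilon$.

Let $\bar r$ be the average of the $r_i$. Summing over $i$, and using that $J$ is Lipschitz in $s$,
$$J(k,0)=E\Big[J(0,k\bar r/p)+\frac1p\sum_{i<k}\big(H(M_i)-r_iM_i/2\big)\Big]+O(\epsilon)+o(1)/\epsilon.$$

For the upper bound, take $r_i\equiv r$. Each summand is then at most $H^*(r)$.

For the lower bound, take $r_i=2H'_+(M_i)$, twice the right derivative. This is nondecreasing in $s_{i+1}$ because $H$ is concave. Each summand equals $H^*(r_i)$, and their sum is at least $kH^*(\bar r)$ by convexity.

Let $p\to\infty$ and then $\epsilon\to0$. ∎

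## 6. The Gaussian sequence model

For any observation $\mathcal D$, write $\ell(\mathcal D)=E[b\mid\mathcal D]$.

For $s$ near $s_*>0$, fix $c_1>0$ with $s\Sigma\succeq c_1^2I_p$. By sufficiency, observing $Z_s$ is equivalent to observing
$$O=c_1\beta+g',\qquad O'=(s\Sigma-c_1^2I_p)^{1/2}\beta+g'',$$
with independent standard Gaussian noises. Suppose $\beta_j$ has law $\mu$ given all observations other than $O_j$. After also seeing $O_j=v$, its law is
$$\mu_v(d\gamma)\propto e^{c_1v\gamma-c_1^2\gamma^2/2}\mu(d\gamma). \tag{7}$$

**Lemma 8 (stability).** Let $s\to s_*$ as $p\to\infty$. Let $\mathcal U$ be independent of $Z_s$ given $\beta$, with $\mathsf I(\beta;\mathcal U)=o(p)$. Then
$$p^{-1}E\|\ell(Z_s,\mathcal U)-\ell(Z_s)\|_1\to0.$$
Moreover, a uniformly random coordinate of $\ell(Z_s,\mathcal U)$ converges in law to $\nu$.

*Proof.* With or without $\mathcal U$, the normalized information is concave in $s$ and converges to $I$. Since $I$ is differentiable at $s_*$, both normalized mean squared errors for $\theta$ tend to $2I'(s_*)$. By orthogonality and $\Sigma\succeq cI_p$,
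$$p^{-1}E\big\|E[\beta\mid Z_s,\mathcal U]-E[\beta\mid Z_s]\big\|^2\to0. \tag{8}$$

We pass from means to marginal laws by compactness. For laws $\mu,\mu'$ on $[-B,B]$ and a continuous function $\chi$, put
$$D_\chi(\mu,\mu')=E|\mu_v(\chi)-\mu'_v(\chi)|,\qquad v=c_1\gamma+G,\quad\gamma\sim\mu'.$$
This is a continuous function on a compact space of pairs of laws.

If $D_{\rm id}(\mu,\mu')=0$, the two families (7) have the same mean for all $v$. Their Laplace transforms are then proportional, so $\mu=\mu'$. Hence for each $\delta>0$ there is a constant with
$$D_\chi\le\delta+C_{\delta,\chi}D_{\rm id}.$$

Choose $\chi$ within $\delta$ of $1_{\{0\}}$ in $L^1(\pi)$. Apply the inequality to the laws of $\beta_j$ given $(O',O_{-j})$ and given $(O',O_{-j},\mathcal U)$. Averaging over $j$ and using (8) bounds the quantity in the lemma by $3\delta+o(1)$.

For the last claim, put $s_0=s\wedge s_*$. Both $(Z_s,\mathcal U)$ and $Z_{s_*}$ are equivalent to $Z_{s_0}$ together with an observation carrying $o(p)$ information. Apply the first claim to each. ∎

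**Lemma 9.** The law $\nu$ has mean $\pi_0$, has no atom at $0$ or $1$, and has $0$ in its support.

*Proof.* In this proof $\ell=\ell(Z_{s_*})$. The mean is clear.

The event $\{\ell_j>1-\epsilon,\ \beta_j\ne0\}$ has probability at most $\epsilon$. Setting $\beta_j$ to zero shifts the mean of $Z_{s_*}$ by a vector of bounded norm. So Cauchy–Schwarz gives $P(\ell_j>1-\epsilon\mid\beta_j=0)\le C\sqrt\epsilon$. This excludes an atom at $1$. Exchanging the roles of null and non-null excludes an atom at $0$.

For the support, we may assume by symmetry that $\pi([\gamma_0,B])=2c>0$ for some $\gamma_0>0$. With probability at least $c$, the law $\mu$ in (7) gives this interval mass at least $c$. In that case $\mu_v(\{0\})\le Ce^{-c_1\gamma_0v}$ for $v\ge0$. Also $P(O_j\ge v\mid O',O_{-j})\ge P(G\ge v+c_1B)$. So for each $\epsilon>0$, $P(\ell_j\le\epsilon)$ is bounded below uniformly in $j$ and $p$. ∎

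It follows that $V(z)/z$ increases continuously and strictly from $0$ to $\pi_0$, and that $z-V(z)$ is strictly increasing. Thus $\Pi$ is continuous and nondecreasing, $\Pi(0)=0$, and $\Pi(q)=1$ for $q\ge\pi_0$. For $0<q<\pi_0$, we have $z_q>0$ and $V(z_q)=qz_q$.

## 7. Proof of Theorem 1

Define
$$\psi(v)=\tfrac{1+v}2\log(1+v)+\tfrac{1-v}2\log(1-v)=\sum_{i\ge1}\frac{v^{2i}}{2i(2i-1)},$$
$$\Gamma_t(\ell)=\frac1p\sum_j\psi(t\ell_j),\qquad d(t)=\int\psi(tv)\,\nu(dv).$$
On $[0,\frac12]$, $\psi$ is 1-Lipschitz and $\psi''\ge1$.

Adding one query of strength $t$ adds $\log(1+tU\ell_j)$ to $\mathcal L$, where $\ell$ is the current posterior. This increment has conditional mean $\Gamma_t(\ell)$. Correspondingly, $pJ$ increases by $\pi_0\psi(t)-E\Gamma_t(\ell)$.

**Step 1: queries have the same value in the two models.** Fix $t$ and $\delta>0$. We claim that for small enough $\epsilon>0$ the following holds. Let $k/p\to\alpha'$ with $|\alpha'-\alpha|\le\epsilon$, and let $N=\lfloor\eta p\rfloor$ with $0<\eta\le\epsilon$. Start from $k$ rows and at most $2N$ queries, and append $N$ queries of strength $t$. Then
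$$\big|N^{-1}(\text{increase in }E\mathcal L)-d(t)\big|\le\delta+o(1). \tag{9}$$

First replace the rows by $Z_s$. By Lemma 8, (9) then holds uniformly for $s$ in some neighborhood of $s_*$, provided $\epsilon$ is small.

The function minimized in Proposition 7 converges locally uniformly to $\Psi$ as $p\to\infty$ and $\epsilon\to0$. For small $\epsilon$, its minimum therefore lies in that neighborhood, both before and after the queries are appended. The change in the minimum lies between the smallest and the largest change over the neighborhood. Proposition 7 now gives (9).

**Step 2: the empirical law, given a few queries.** Let $\ell^{(0)}=\ell^{k,N}$ be the posterior given $k$ rows and $N$ queries of strength $\frac12$. Let $\ell^{(l)}$ be the posterior after $l$ further queries of strength $t$. By convexity, $\gamma_l=E\Gamma_t(\ell^{(l)})$ is nondecreasing in $l$.

Applying (9) to the further queries numbered $N+1,\dots,2N$ gives $\gamma_N\le d(t)+\delta+o(1)$.

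A query of strength $t$ can be simulated from one of strength $\frac12$, by multiplying the answer by an independent sign. So $\gamma_0$ is at least the value of $E\Gamma_t$ given $k$ rows and $N$ queries of strength $t$. By (9) and monotonicity, $\gamma_0\ge d(t)-\delta-o(1)$.

Since $\ell^{(l)}$ is a martingale and $\psi''\ge1$, it follows that
$$\frac{t^2}pE\|\ell^{(l)}-\ell^{(0)}\|^2\le4\delta+o(1)\qquad(l\le N). \tag{10}$$

Consider the increase in $\mathcal L$ over the first $N$ further queries, divided by $N$. It differs from $N^{-1}\sum_{l<N}\Gamma_t(\ell^{(l)})$ by an average of bounded martingale differences. By Lemma 4, it also concentrates around its mean. Together with (9) and (10), this gives
$$E|\Gamma_t(\ell^{k,N})-d(t)|\le\delta+2\sqrt\delta+o(1).$$

The constants and the functions $v\mapsto\psi(tv)$ span a dense subspace of $C[0,1]$. Indeed, a signed measure annihilating them has all even moments zero, so it vanishes. Hence, for every continuous $\chi$,
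$$\lim_{\alpha'\to\alpha,\ \eta\downarrow0}\ \limsup_{p\to\infty}\,E\Big|\frac1p\sum_j\chi(\ell^{k,N}_j)-\int\chi\,d\nu\Big|=0. \tag{11}$$

**Step 3: calibration, given a few queries.** This is a pinning argument, as in [17]. Take $k=n$ and $t=\frac12$. Let $\mathbf C_l$ be the posterior covariance of $b$ at stage $l$.

A query $(j,U)$ changes $\ell_i$ by $tU(\mathbf C_l)_{ij}/(1+tU\ell_j)$. This has magnitude at least $|(\mathbf C_l)_{ij}|/3$. The squared increments of the martingale $\ell^{(l)}$ have total expectation at most $p$. So some $l<N$ satisfies $E\|\mathbf C_l\|_F^2\le9p^2/N$.

For this $l$ and any selection rule $R$,
$$E\Big(\sum_{j\in R}(b_j-\ell_j^{(l)})\Big)^2\le p\,E\|\mathbf C_l\|_F=o(p^2).$$
By (10),
$$p^{-1}E\Big|\sum_{j\in R}(b_j-\ell^{n,N}_j)\Big|\le4\sqrt\delta+o(1). \tag{12}$$

**Step 4: removing the queries.** We try all possible answers and let the audit choose among them. Put
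$$e(k,N)=\tfrac1pE\|b-\ell^{k,N}\|^2=\pi_0-\tfrac1pE\|\ell^{k,N}\|^2,\qquad e_*=\pi_0-\int v^2\,\nu(dv).$$

Fix $\alpha'<\alpha$, and set $k=\lfloor\alpha'p\rfloor$ and $m=n-k$. For $\mathbf u\in\{\pm1\}^N$, let $\ell[\mathbf u]$ be the posterior computed from the first $k$ rows, the query indices, and the hypothetical answers $\mathbf u$.

Compute $\mathbf h=(h_T(S_j))_j$ from the other $m$ rows. Let $\hat{\mathbf u}$ minimize $\|\ell[\mathbf u]-\mathbf h\|$. Comparing with the true answers,
$$\|\ell[\hat{\mathbf u}]-b\|^2\le\|\ell^{k,N}-b\|^2+4\max_{\mathbf u}\big|\ell[\mathbf u]\cdot(\mathbf h-b)\big|.$$

Apply Lemma 2 with $d=p$ and $\lambda=N$, conditionally on $\beta$, the first $k$ rows and the indices. The union bound over $\mathbf u$ fails with probability at most $2(2/e)^N\to0$.

The estimator $\ell[\hat{\mathbf u}]\in[0,1]^p$ uses only the $n$ rows and independent randomness. Therefore
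$$e(n,0)\le e(k,N)+4C_0L_T\sqrt{\frac N{p\wedge m}}+\frac4pE\sum_j|F(T\mu_j)-b_j|+o(1).$$
Let $p\to\infty$, then $\eta\to0$, then $T\to\infty$, and finally $\alpha'\uparrow\alpha$. By (5) and (11), $\limsup e(n,0)\le e_*$.

By orthogonality,
$$p^{-1}E\|\ell^{n,N}-\ell^{n,0}\|^2=e(n,0)-e(n,N).$$
By (11), this tends to zero as $p\to\infty$ and then $\eta\to0$. So (11) gives part (a), and (12) gives part (b). ∎

## 8. Proof of Theorem 2

By Theorem 1(a), the sum of the $\lceil zp\rceil$ smallest $\ell_j$ equals $pV(z)+o_P(p)$, uniformly in $z$. With Theorem 1(b), every selection rule therefore satisfies
$$|R\cap\mathcal H_0|/p\ge V(|R|/p)-o_P(1). \tag{13}$$

**Part (a).** Let $(z,f)$ be a subsequential limit in law of $(|R|/p,\mathrm{FDP})$. By (13), $V(z)\le fz$, so $z\le z_f$. The corresponding limit of the TPP is
$$\frac{z-fz}{1-\pi_0}\le\frac{z-V(z)}{1-\pi_0}\le\Pi(f).$$
Since $\Pi$ is continuous, part (a) follows.

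**Part (b).** Validity was proved in Section 4. Together with part (a), it gives $\mathrm{TPP}\le\Pi(q)+o_P(1)$. It remains to prove the lower bound.

For large $p$, round each $\beta_j$ away from zero to the grid. This preserves $b$, and changes the law of the data by a relative entropy of $O(n/D^2)=o(1)$. Rounding the prior weights changes the product prior by $O(D\log p/p)=o(1)$ in total variation. Rounding $\sigma$ costs a relative entropy of $O(n/p^2)$.

So some listed model gives a joint law of $b$ and the data within total variation $\delta_p=o(1)$ of the truth. Let $\tilde\ell$ be its posterior and $\ell$ the true posterior, both from the first $n-m$ rows. Comparing joint and marginal densities gives $E|\tilde\ell_j-\ell_j|\le4\delta_p$.

Fix $0<q'<q$. Let $R'$ be the listed set of the $\lceil z_{q'}p\rceil$ variables with the smallest $\tilde\ell_j$. Theorem 1 applies to the first $n-m$ rows, since $m=o(n)$. It gives $\mathrm{FDP}(R')\le q'+o_P(1)$.

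We have $L_T=p^{o(1)}$ and $mT^2/p\to\infty$. Lemma 2 and (5) therefore give
$$\mathrm{cert}(R')=\mathrm{FDP}(R')+o_P(1).$$
Thus, with probability tending to one, $|\widehat R_q|\ge z_{q'}p$ and $\mathrm{FDP}(\widehat R_q)\le q$.

If $q\le\pi_0$, this yields $\mathrm{TPP}\ge(1-q)z_{q'}/(1-\pi_0)-o_P(1)$. The bound tends to $\Pi(q)$ as $q'\uparrow q$. If $q>\pi_0$, take $q'=\pi_0$. Then $\widehat R_q=[p]$ with probability tending to one.

**Part (c).** The upper bound follows from part (a) and Jensen's inequality. It uses only $E\,\mathrm{FDP}\le q$ under (1).

For the lower bound, write $\overline\Pi(q)=w\Pi(q_1)+(1-w)\Pi(q_2)$ with $w\in[0,1]$ and $wq_1+(1-w)q_2=q$. Use $\widehat R_{q_1}$ with probability $w$ and $\widehat R_{q_2}$ otherwise, where $\widehat R_0=\varnothing$ and $\widehat R_1=[p]$. ∎

## 9. Proof of Theorem 3

We handle the data-dependent threshold by flipping one sign at a time, as in [2]. For an integer $k\ge0$, let $\tau_k$ be the smallest nonzero $t\in\{|W_1|,\dots,|W_p|\}$ such that
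$$\#\{j:W_j\le-t\}\le q\,\#\{j:W_j\ge t\}+2k.$$
Set $\tau_k=\infty$ if there is none, and let $R_k=\{j:W_j\ge\tau_k\}$.

These sets increase with $k$, and $R_0$ contains the output of the filter. Choose a deterministic $k\le\sqrt p$ with $E|R_{k+1}|-E|R_k|\le\sqrt p$. It suffices to bound the power of $R=R_k$.

Let $R^-$ be the set of $j$ that would belong to $R$ if $X_j$ and $\widetilde X_j$ were swapped. One swap changes each count in the threshold condition by at most one. So the threshold $\tau_k$ after the swap is at least the original $\tau_{k+1}$. Hence $R^-\subseteq\{j:W_j\le-\tau_{k+1}\}$, and
$$E|R^-|\le q\,E|R|+O(\sqrt p). \tag{14}$$
Pass to a subsequence along which $E|R|/p\to z$.

**Part (a).** When $\beta_j=0$, the swap at $j$ preserves the law of $(X,\widetilde X,Y)$. So $E|R\cap\mathcal H_0|=E|R^-\cap\mathcal H_0|$.

Apply (13) and convexity of $V$ to $R$ and to the complement of $R^-$. With (14), this gives
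$$V(z)-o(1)\le\tfrac1pE|R\cap\mathcal H_0|\le V(1)-V(1-qz)+o(1).$$
Thus $z\le z'_q$. The limiting power is at most $(z-V(z))/(1-\pi_0)$, which proves the first inequality.

Since $\nu(\{1\})=0$, we have $V(1)-V(1-qz)<qz$ for every $z>0$. Together with $V(z_q)=qz_q$ and $z_q>0$, this forces $z'_q<z_q$. The strict inequality follows because $z-V(z)$ is strictly increasing.

**Part (b).** Let $D_j=X_j-\widetilde X_j$. Swap invariance gives $E[D_j\cdot D_l]=0$ for $j\ne l$, and also that $\widetilde X$ has the law of $X$. So
$$\sum_jE\|D_j\|^2=E\|(X-\widetilde X)\mathbf 1\|^2\le4n\,\mathbf 1^\top\Sigma\mathbf 1=4np\lambda.$$

The swap at $j$ changes only the conditional law of $Y$ given $(\beta,X,\widetilde X)$. The resulting relative entropy is at most $KB^2E\|D_j\|^2/(2p)$. Squared Hellinger distance is at most relative entropy, so
$$\sum_j\Big(\sqrt{P(j\in R)}-\sqrt{P(j\in R^-)}\Big)^2\le2KB^2n\lambda.$$
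The triangle inequality in $\mathbb R^p$ and (14) give $z(1-\sqrt q)^2\le2KB^2\alpha\lambda$. This proves the power bound.

Finally, the isotropic sequence model is equivalent to the present one together with the single observation $\sqrt{s(1-\lambda)/p}\,\mathbf 1\cdot\beta+G$. That observation has bounded variance, so it carries $O(1)$ information. Hence $I$ does not depend on $\lambda$. By (2), neither does $s_*$. By Lemma 8, neither does $\nu$. ∎

## 10. Proof of Theorem 4

Subtracting $hX\xi/\sqrt n$ from $Y$ preserves the null hypothesis. After this subtraction,
$$Y=X\beta/\sqrt p+h\boldsymbol\zeta/\sqrt n+e,\qquad \boldsymbol\zeta\sim N(0,I_n),\quad e\sim N(0,\sigma^2I_n),$$
and $\boldsymbol\zeta$ is observed.

Let $\mathbb P_0$ be the law with the middle term deleted. It is a mixture of null laws. We work under $\mathbb P_0$. For a posterior draw $\beta'$, put $e'=Y-X\beta'/\sqrt p$, and let $\bar e=\langle e'\rangle$.

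**The residual overlap.** Let $\mathsf h(v)$ be the limit of $n^{-1}$ times the conditional differential entropy of $Y$ given $X$, at noise variance $v$. By Proposition 7 and (4),
$$\mathsf h(v)=\alpha^{-1}\min_{s>0}\big\{I(s)+\tfrac12(vs-\alpha\log s)\big\}+\text{const}.$$
The minimizer at $v=\sigma^2$ is unique, so $\mathsf h'(\sigma^2)=s_*/(2\alpha)=1/(2\tau_*^2)$.

Let $f$ be the conditional density of $Y$ given $X$. For fixed small $\epsilon$ of either sign,
$$\log\big\langle\exp(-\epsilon\,e\cdot e'/\sigma^2)\big\rangle=\log f(Y+\epsilon e)-\log f(Y)+\frac{\epsilon^2\|e\|^2}{2\sigma^2}.$$
By Lemma 4 and the law of large numbers, each term on the right is within $o_P(n)$ of its mean. Nonnegativity of relative entropy gives
$$E\log f(Y+\epsilon e)\le-n\,\mathsf h\big((1+\epsilon)^2\sigma^2\big)+o(n).$$
Hence
$$n^{-1}\log\big\langle\exp(-\epsilon\,e\cdot e'/\sigma^2)\big\rangle\le-\epsilon\sigma^2/\tau_*^2+o(\epsilon)+o_P(1).$$
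Chernoff's bound, with both signs of $\epsilon$, yields $e\cdot e'/n\to\sigma^4/\tau_*^2$ in probability. The convergence also holds in $L^1$, by uniform integrability.

Since $\|e\|^2/n\to\sigma^2$, the two-draw argument of Lemma 6 now gives two conclusions:

- $\|\bar e\|^2/n\to\sigma^4/\tau_*^2$ in probability.
- The posterior law of $\boldsymbol\zeta\cdot(e'-\bar e)/\sqrt n$ converges weakly in probability to $N(0,\sigma^2-\sigma^4/\tau_*^2)$.

**The likelihood ratio.** Put $S=\boldsymbol\zeta\cdot\bar e/\|\bar e\|$, using any fixed unit vector if $\bar e=0$. Under every null law, $S$ is exactly $N(0,1)$ given $(X,Y)$. So the CRT with statistic $S$ rejects when $S>\Phi^{-1}(1-a)$.

By the two conclusions above and lower semicontinuity of exponential moments, the likelihood ratio of the alternative to $\mathbb P_0$ satisfies
$$\Big\langle\exp\frac{h\,\boldsymbol\zeta\cdot e'}{\sigma^2\sqrt n}\Big\rangle\exp\Big(-\frac{h^2\|\boldsymbol\zeta\|^2}{2\sigma^2n}\Big)\ \ge\ \exp\Big(\frac{hS}{\tau_*}-\frac{h^2}{2\tau_*^2}\Big)-o_P(1).$$
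The left side and the exponential on the right are nonnegative and have mean one. The law of that exponential does not depend on $p$. By Scheffé's argument, their difference tends to zero in $L^1(\mathbb P_0)$.

The Neyman–Pearson lemma now gives the stated upper bound, and shows that the test based on $S$ attains it. The identity $\tau_*^2=\sigma^2+2I'(s_*)$ is the first-order condition in (2). ∎

Likelihood-ratio statistics were already known to be optimal for the CRT [16, 25]. The contribution of Theorem 4 is their exact limiting power with a high-dimensional nuisance parameter, which [25] could only simulate.

## References

1. T. Ahn, L. Lin, S. Mei. Near-optimal multiple testing in Bayesian linear models with finite-sample FDR control. arXiv:2211.02778.
2. R. F. Barber, E. Candès, R. Samworth. Robust inference with knockoffs. *Ann. Statist.*, 2020.
3. J. Barbier, F. Krzakala, N. Macris, L. Miolane, L. Zdeborová. Optimal errors and phase transitions in high-dimensional generalized linear models. *PNAS*, 2019.
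4. J. Barbier, N. Macris. The adaptive interpolation method. *Probab. Theory Related Fields*, 2019.
5. J. Barbier, N. Macris, A. Maillard, F. Krzakala. The mutual information in random linear estimation beyond i.i.d. matrices. arXiv:1802.08963.
6. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford, 2013.
7. E. Candès, Y. Fan, L. Janson, J. Lv. Panning for gold: model-X knockoffs for high-dimensional controlled variable selection. *JRSS B*, 2018.
8. M. Celentano, A. Montanari, Y. Wei. The Lasso with general Gaussian designs with applications to hypothesis testing. *Ann. Statist.*, 2023.
9. D. Guo, S. Shamai, S. Verdú. Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inf. Theory*, 2005.
10. D. Guo, S. Verdú. Randomly spread CDMA: asymptotics via statistical physics. *IEEE Trans. Inf. Theory*, 2005.
11. L. Hidmi, A. Weinstein. Empirical Bayes variable selection with Lasso statistics in the AMP framework. arXiv:2602.08486.
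12. J. Jin. Proportion of non-zero normal means: universal oracle equivalences and uniformly consistent estimators. *JRSS B*, 2008.
13. X. Li, W. Fithian. Whiteout: when do fixed-X knockoffs fail? arXiv:2107.06388.
14. Y. Li, Z. Fan, S. Sen, Y. Wu. Random linear estimation with rotationally-invariant designs: asymptotics at high temperature. arXiv:2212.10624.
15. M. Liu, E. Katsevich, L. Janson, A. Ramdas. Fast and powerful conditional randomization testing via distillation. *Biometrika*, 2022.
16. E. Katsevich, A. Ramdas. On the power of conditional independence testing under model-X. *Electron. J. Stat.*, 2022.
17. A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.*, 2008.
18. A. Montanari, B. Saeed. Universality of empirical risk minimization. *COLT*, 2022.
19. J.-C. Mourrat. Hamilton–Jacobi equations for mean-field disordered systems. *Ann. H. Lebesgue*, 2021.
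20. M. Payaró, D. Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. *IEEE Trans. Inf. Theory*, 2009.
21. G. Reeves, H. Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Trans. Inf. Theory*, 2019.
22. M. Sáenz, P. Sur. Characterizing finite-dimensional posterior marginals in high-dimensional GLMs via leave-one-out. arXiv:2601.00091.
23. A. Spector, W. Fithian. Asymptotically optimal knockoff statistics via the masked likelihood ratio. arXiv:2212.08766.
24. D. Tieplova, S. Lahiry, J. Barbier. Information-theoretic limits and approximate message-passing for high-dimensional time series. arXiv:2501.13625.
25. W. Wang, L. Janson. A power analysis of the conditional randomization test and knockoffs. arXiv:2010.02304.
26. A. Weinstein, W. Su, M. Bogdan, R. F. Barber, E. Candès. A power analysis for model-X knockoffs with $\ell_p$-regularized statistics. *Ann. Statist.*, 2023.
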